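# Prelocalization outlasts the scale $e^{a/W}$ in the two-dimensional Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Indicators of quantum chaos in the two-dimensional (2D) Anderson model have been reported to cross over to localization at a fixed value of $u=(W\ln V)^{-1}$, where $W$ is the disorder strength and $V$ the number of sites. This corresponds to a localization length $e^{a/W}$. We prove that this is not the weak-disorder law for Gaussian site energies, away from the center and edges of the band. For some $c>0$, all such eigenstates obey $|\psi(x)|^2\le V^{-1}\exp(CW^{-2/3})$ up to linear sizes $\exp(W^{-1-c})$, with overwhelming probability. Their participation entropy therefore takes its chaotic value, to leading order, at every fixed $u>0$.

## I. INTRODUCTION

A disordered system that localizes in the thermodynamic limit can look chaotic over an enormous range of sizes. The 2D Anderson model [1] is the standard example. Scaling theory predicts localization at every disorder strength [2], and weak-localization theory predicts a localization length with $\ln\xi\propto W^{-2}$ [3].

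Numerical work has suggested a different law. Šuntajs, Prosen and Vidmar [4] studied several indicators of quantum chaos on up to $10^6$ sites. They found a scale-invariant point at $u^*\approx0.015$, and data collapses with $\xi=\exp[1/(2u^*W)]$, a form they took from Ref. [5]. They called the chaotic side, $u>u^*$, prelocalization.

Rigorous results have not separated the two laws. A recent preprint reports pure point spectrum for uniform disorder of any strength [6], without a quantitative bound on $\xi$. The lower bounds we know in the literature are powers of $1/W$ [7,8]. For 2D random band matrices, where the bandwidth $b$ plays the role of $1/W$, Lai and Yang proved $\ln\xi\ge b^{1-\varepsilon}$ [9]. They also showed that the uniform entrywise local law fails beyond exponent one. Here we pass exponent one in the Anderson model itself.

### A. Anderson model

On the periodic $L\times L$ lattice, with $V=L^2$, consider

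$$H=H_0+\operatorname{diag}(v_x),\qquad (H_0\psi)(x)=-\sum_{|y-x|=1}\psi(y).\tag{1}$$

The $v_x$ are independent centered Gaussians of variance $\lambda^2=W^2/12$, the variance of the box distribution used in Ref. [4]. Fix a compact set $J\subset(-4,4)\setminus\{0\}$. Normalized eigenstates are denoted by $\psi$, and their energies by $E_\psi$.

### B. Scaling of the localization length

**Theorem.** *There are $c,\lambda_0>0$, depending only on $J$, with the following property. Let $\lambda<\lambda_0$ and $\lambda^{-10}\le L\le\exp(\lambda^{-1-c})$. With probability at least $1-\exp(-\frac12\lambda^{-1-2c})$,*

$$\sum_{\psi:\,|E_\psi-E|\le1/V}|\psi(x)|^2\le\frac{\exp(\lambda^{-2/3})}{V}\qquad\text{for all }x\text{ and all }E\in J.\tag{2}$$

In particular, the participation entropy $S_{\rm P}=\ln\sum_x|\psi(x)|^4$ of every eigenstate in $J$ lies between $-\ln V$ and $-\ln V+\lambda^{-2/3}$. At any fixed $u>0$ this gives

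$$S_{\rm P}/\ln V=-1+O(W^{1/3}),\qquad W\to0.\tag{3}$$

Localization on the length $\exp[1/(2u^*W)]$ would instead give the limit $-u/u^*$ for $u<u^*$. The theorem also has an infinite-volume form.

**Corollary.** *Let $L=\lfloor\exp(\lambda^{-1-c})\rfloor$, with a possibly smaller $c$, and fix an $L\times L$ box in $\mathbb Z^2$. With probability tending to one as $\lambda\to0$, every normalized eigenfunction on $\mathbb Z^2$ with energy in $J$ obeys $|\psi(x)|^2\le L^{-1/3}$ throughout the box.*

We reveal the potential gradually while lowering an artificial self-energy. The characteristic flow is due to von Soosten and Warzel [10], and $\ell^r\to\ell^{r'}$ resolvent bounds were used for this model in Ref. [8]. In dimensions $d\ge3$, Refs. [11,12] use a self-consistent diagonal, fourth moments of resolvent rows, the entrywise square of the resolvent and the Laplacian defined by the Ward identity. All of these appear below.

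Three obstacles arise when $W\ln V$ becomes large.

1. The local density of states is no longer uniformly controlled. We normalize it at every scale and adapt the rate of revelation site by site.
2. A single scale must fail with probability much smaller than $e^{-1/\lambda}$. We achieve this by propagating an $L^{4/3}\to L^4$ bound on the resolvent. Rare configurations at the ballistic scale (cf. Ref. [13]) require a separate argument.
3. Conductance fluctuations accumulate over many scales. We show that their variances form a harmonic series.

Section II proves the theorem. Appendix A collects estimates without disorder, and Appendix B treats the ballistic scale.

## II. INDICATORS ALONG A RESOLVENT FLOW

Fix $E\in J$. We choose, in this order, a small step $\theta$, a small exponent $c$, a large exponent $q$, and $\lambda_0$. Set

$$g=\lambda^{-2},\quad\Gamma=g^c,\quad p=\Gamma\sqrt g,\quad K=\Gamma^{1/20},\quad\delta=g^{-\theta/200},\quad\epsilon=g^{-1/11}.$$

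Constants $C$ do not depend on $c,q,\lambda,L$. Those multiplying $\sqrt\theta$ do not depend on $\theta$ either. We write $a\prec b$ for $a\le\Gamma^Cb$. Since $\ln V=o(p)$, we may discard $V^C$ events of probability $e^{-p}$.

*States.* A state consists of the revealed potential $v$, the unrevealed variances $\tau_x$, and a diagonal self-energy $\zeta$ with $\operatorname{Im}\zeta>0$. Its resolvent $G=(H_0+v-E-\zeta)^{-1}$ is complex symmetric. Given a unit $w>0$, define $\sigma,\nu,\eta,Q,T,F$ by

$$\tau_x=w\sigma_x,\quad\zeta_x=w(\sigma_xG_{xx}+\nu_x),\quad\eta=\frac{\operatorname{Im}\zeta}{w},\quad Q_x=\operatorname{Im}G_{xx},\quad T=G\circ\bar G,\quad F=G\circ G,$$

where $\circ$ is the entrywise product.

Each site has mass $w$, so $\int_x=w\sum_x$. These matrices act as integral kernels, and functions act by multiplication. We write $\|\cdot\|_r$ and $\|\cdot\|_{r\to r'}$ for the resulting norms, and $\|\cdot\|=\|\cdot\|_{2\to2}$. The $L^r$ norm of a kernel in both variables is $|\cdot|_r$, and $G_y$ denotes a column. The Ward identity reads

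$$\operatorname{Im}G=G\eta\bar G,\qquad T\eta=Q.\tag{4}$$

For a positive function $\gamma$, the gauge transformation

$$G\to\gamma^{-1/2}G\gamma^{-1/2},\qquad v\to\gamma v,\qquad\zeta\to\gamma\zeta,\qquad\tau\to\gamma^2\tau$$

preserves this structure, with $H_0-E$ replaced by another real symmetric matrix. The choice $\gamma=Q$ normalizes $Q$ to one.

*Flows.* Revealing at a predictable rate $\alpha=-\dot\sigma$ means $dv=w\sqrt\alpha\,d\beta$, where $\beta$ is a standard Brownian motion in real $L^2$. In the original gauge, $\exp[i\sum k_xv_x+\frac12\sum k_x^2(\lambda^2-\tau_x)]$ is a bounded martingale. Hence the fully revealed potential has the law in Eq. (1), whatever rates are used.

With $h=(v-\zeta)/w$, Itô's formula gives $dG=-G\,dh\,G+G\,dh\,G\,dh\,G$. We use two rules for $\zeta$, and both lead to

$$dG=dY+\Delta\,ds,\qquad dY=-G\,(\Xi\,d\beta)\,G.\tag{5}$$

The *characteristic flow* is $d\zeta_x=-w\alpha_xG_{xx}\,ds$. It has $\Xi=\sqrt\alpha$ and $\Delta=0$.

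The *self-consistent flow* prescribes $\sigma(s)$ and $\nu(s)$. By the implicit function theorem, it exists while $1/\eta$ and $U=(1-\sigma F)^{-1}$ stay bounded. Here

$$dh_x=\sqrt{\alpha_x}\,d\beta_x+(\alpha_xG_{xx}-\dot\nu_x)\,ds-\sigma_x\,dG_{xx}.$$

The term $\alpha_xG_{xx}$ cancels the diagonal Itô term. Solving for the martingale and drift parts gives

$$\Xi=U\sqrt\alpha,\qquad\Delta=G(\Sigma+\varrho)G,\qquad\Sigma=(\Xi\Xi^{\mathsf T}-\alpha)\circ G,$$

$$\varrho=\sigma\operatorname{diag}\Delta+\dot\nu=U[\sigma\operatorname{diag}(G\Sigma G)+\dot\nu].\tag{6}$$

*Reference kernel.* On $\mathbb Z^2$, let $G^0=(H_0-E-\lambda^2m)^{-1}$ with $m=G^0_{xx}$ and $\operatorname{Im}m>0$. Let $P_0$ be the stochastic matrix $\lambda^2|G^0_{xy}|^2$, periodized to the torus. Define

$$\mathcal R_t(X)=e^{-t}X[1-(1-e^{-t})X]^{-1},\quad P_t=\mathcal R_t(P_0),\quad w_t=\lambda^2(\operatorname{Im}m)^2e^{-t},\quad\ell_t=ge^{t/2}.$$

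The maps $\mathcal R_t$ form a semigroup, and $w_t\ell_t^2\asymp g$. Appendix A shows that $P_t$ has exponential tails on the scale $\ell_t$. It also shows that, with $w=w_t$ and $L\ge\ell_t$,

$$\|P_t\|_{1\to2}^2\le\frac{(\ln g)^C}{g},\qquad C^{-1}\min(1,\ell_t^2k^2)\le1-|\hat P_t(k)|\le C\ell_t^2k^2.\tag{7}$$

### A. Matrix elements of the resolvent

Suppose that

$$\eta\ge1/C,\qquad Q\le C,\qquad\|G\|_{1\to4}^4\le CI,\qquad\|G\|_{4/3\to4}^2\le C\kappa,\tag{8}$$

where $g^{-1}\le I\le g^{-1/20}\kappa$ and $\kappa\le g^{-1/3}$. By Eq. (4), the norms $\|G\|$, $\|G\|_{1\to2}$ and $\|T\|_{r\to r}$ are bounded, and $\|G\|_{2\to4}=\|G\|_{4/3\to2}\le C\kappa^{1/4}$. Thus $\|G\phi G_y\|_4^2\le C\sqrt\kappa\,(T|\phi|^2)_y$. Since $\|T\|_{1\to2}\le C\sqrt I$, integration over $y$ gives

$$|G\phi G|_4\le C(I\kappa)^{1/4}\|\phi\|_2,\qquad\iint(T_{xy}+I)\,|(G\phi G)_{xy}|^2\le C\sqrt{I\kappa}\,\|\phi\|_2^2.\tag{9}$$

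Either factor $G$ may be conjugated.

**Lemma 1.** *Let Eqs. (5) and (8) hold up to a stopping time at most $\theta$, with $\|\Xi\|\le C$ and $Y(0)=0$. In this lemma $p\ge1$ and $\theta\le1$ are arbitrary. Each statement below holds up to that time, outside an event of probability $CVe^{-p}$.*

*(a) $|Y_{xx}|\le C\sqrt{pI}$ for all $x$.*

*(b) If $\|TT_y\|_2\le a^2$ throughout, then $\|Y_y\|_4\le C\sqrt\theta\,a+C\sqrt{p\kappa}\,I^{1/4}$.*

*(c) For fixed sets $A,B$ of mass at most $g^2$,*

$$\|1_A[G(s)-G(0)]1_B\|_{4/3\to4}\le C(g^{-1/200}+\sqrt{p\kappa})\sqrt\kappa+C\sup\|\Delta\|_{4/3\to4}.$$

*(d) Suppose the kernels of $\Xi\Xi^{\mathsf T}-\alpha$ and $\Xi\Xi^*-\alpha$ are bounded by $C(T_{xy}+I)$. Then for $X=T$ and for $X=F$,*

$$\Big\|X(s)-X(0)-\int_0^sX\alpha X\Big\|\le C\sqrt p\,(I\kappa)^{1/4}+C\sup\big(\|G\circ\Delta\|+\|\bar G\circ\Delta\|\big).$$

*Proof.* (a) The quadratic variation has rate at most $C\|G_x\|_4^4$.

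(b) Consider any continuous $L^4$-valued martingale $Y$ starting at zero. Suppose its pointwise variation rate has $L^2$ norm at most $a_1^2$, and every unit linear functional of it has variation rate at most $a_2^2$. By Itô's formula, $N=(\theta^2a_1^4+\|Y\|_4^4)^{1/4}$ has drift at most $Ca_1^2/N\le Ca_1/\sqrt\theta$ and variation rate at most $a_2^2$. So, outside probability $e^{-p}$,

$$\sup\|Y\|_4\le C\sqrt\theta\,a_1+C\sqrt p\,a_2.\tag{10}$$

The pointwise rate of $Y_{xy}$ is at most $C(TT)_{xy}$. Also $\|G\phi G_y\|_4\le C\sqrt\kappa\,I^{1/4}\|\phi\|_2$, which bounds $a_2$.

(c) It suffices to test against nonnegative $\phi',\phi$ in the unit balls of $L^{4/3}(A)$ and $L^{4/3}(B)$. Put $M=g^{1/50}/\kappa$, and split each function at the heights $M^{-3/4}$ and $g^3$.

The lowest part has $L^2$ norm at most $M^{-1/4}$, so it contributes at most $C(\kappa/M)^{1/4}=Cg^{-1/200}\sqrt\kappa$. The highest part has $L^1$ norm at most $1/g$ and is negligible. For the middle parts we have $\phi\le g^3$ and $\|\phi\|_1\le M^{1/4}$, and it remains to bound $\langle\phi',Y\phi\rangle$.

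We combine Maurey's sampling with the entropy method of PAC-Bayesian analysis [14]. Let $n=\lceil\sqrt{MI}/\kappa\rceil$. A sample is the unit-mass spike at $x$ with probability $w\phi_x/M^{1/4}$, and is zero with the remaining probability. Let $\hat\phi$ be $M^{1/4}$ times the mean of $n$ independent samples. Then $\mathbb E\hat\phi=\phi$. Since $L^4$ has type 2, at every time

$$\mathbb E\|G\hat\phi\|_4^2\le C\kappa+C\sqrt{MI}/n\le C\kappa.$$

Sample $\hat\phi'$ independently. For fixed samples, $y=\operatorname{Re}\langle\hat\phi',Y\hat\phi\rangle$ is a martingale with variation rate at most $C\|G\hat\phi\|_4^2\|G\hat\phi'\|_4^2$. The sample average of its quadratic variation $[y]$ is therefore at most $C\kappa^2$.

Now average $\exp(\vartheta y-\vartheta^2[y]/2)$ over a fixed sampling law, in which each sample is zero with probability $1/2$ and otherwise has a uniform position in its set. This positive martingale stays below $e^p$ outside probability $e^{-p}$. Every sampling law above has relative entropy at most $Cn\ln g$ with respect to the fixed one. The Gibbs variational inequality gives, simultaneously for all middle parts,

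$$\vartheta\operatorname{Re}\langle\phi',Y\phi\rangle\le C\vartheta^2\kappa^2+Cn\ln g+p.$$

Take $\vartheta=\pm\sqrt{n\ln g+p}/\kappa$ and use $n\kappa\le2g^{-3/200}$. The imaginary part is treated in the same way.

(d) The noise at $z$ enters $dT$ through the symmetric kernel $N^z_{xy}=\bar G_{xy}G_{xz}G_{zy}$ and its conjugate. By Eq. (9),

$$\int_z\|N^zf\|_2^2\le C\sqrt{I\kappa}\,\|f\|_2^2.\tag{11}$$

A continuous $V\times V$ matrix martingale whose row and column variations have norm at most $b^2$ stays below $Cb\sqrt p$ outside probability $CVe^{-p}$ [15]. This bounds the martingale part.

The Itô term is $T\alpha T$ plus an operator with bilinear form

$$\iint(\Xi\Xi^*-\alpha)_{zz'}(Gf\bar G)_{zz'}(Gf'\bar G)_{zz'}.$$

That operator has norm at most $C\sqrt{I\kappa}$ by Eq. (9). Removing the conjugations gives the claim for $F$. ∎

### B. One step of the flow

At time $t$, partition the torus into a grid of rectangular *cells* with sides in $[\rho_t,2\rho_t]$, where $\rho_t=\Gamma^{10}\ell_t$. A cell has mass $\prec g$. Let $d_{AB}$ be the distance between cell centers in units of $\rho_t$, and set

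$$Z(A,B)^4=\int_A\!\int_B|G|^4+g^{-1}\max_{y\in A}\int_B|G_y|^4.$$

Let $e^{t_0}=\Gamma^6$, $I=\Gamma^{10}/g$, and $\kappa=\max\{g^{-3/4},\,\Gamma^{-3/2}g^{-1/2}e^{-(t-t_0)/2}\}$. Note that $K^4\sqrt{p\kappa}\to0$. We call a state *regular at time $t$* if, with $w=w_t$:

- **(R1)** $Q=1$, $|\sigma-1|\le g^{-1/5}$ and $|\nu|\le g^{-2/9}$.
- **(R2)** $\|G\|_{1\to4}^4\le I$ and $\|G\|_{4/3\to4}^2\le\kappa$.
- **(R3)** $Z(A,B)\le b_{AB}:=g(K/d_{AB})^q$ for all $A\ne B$.
- **(R4)** $\|F\|\le\delta$.
- **(R5)** $\|T-P_t\|\le\delta$.

Appendix B constructs a regular state at $t_0$ with $\|T-P_{t_0}\|\le\epsilon$. We continue in steps of length $\theta$ as long as $\rho_t\le L/100$.

In a step we keep $w$ fixed and run the self-consistent flow with

$$\sigma(s)=e^{-s}\sigma(0)^{1-s/\theta},\qquad\nu(s)=(1-s/\theta)\nu(0).$$

Thus $\alpha=e^{-s}+O(g^{-1/5})$. At the end we replace $w$ by $e^{-\theta}w$ and normalize $Q$. We stop early if $|Q-1|$ reaches $g^{-1/5}$, if a quantity in (R2)–(R4) reaches twice its bound, or if $\|e^{-s}T-P_{t+s}\|$ reaches $3\delta$.

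**Lemma 2.** *Start from a regular state. Outside probability $V^Ce^{-p}$ the step is completed, the new state has $\nu=0$ and satisfies (R1)–(R4), and*

$$\|T_{\rm new}-\mathcal R_\theta(T_{\rm old})\|\le C\epsilon.\tag{12}$$

*Proof.* All estimates refer to times before the stop.

*Distant cells.* For $d_{AB}>K^2$ and large $q$, (R3) gives $Z(A,B)\le g^{-20}d_{AB}^{-100}$. The kernels that we decompose into cells, here and in Sec. II C, are dominated by products of entries of $G$ linking all their arguments. By Hölder's inequality, a configuration of cells of diameter $d>3K^2$ contributes $O(g^{-10}d^{-50})$. We omit these terms. Near a given cell there remain $\prec1$ configurations, which we estimate one at a time.

The second term of $Z$ amounts to an extra atom of mass $1/g$ at $y$. Since $1/g\le I\le\kappa$, this atom changes none of the operator bounds we use.

*Drift.* We have $U=1+\sigma F+\sigma FU\sigma F$, and any kernel $FXF$ is bounded by $CI\|X\|$. So the hypothesis of Lemma 1(d) holds. It follows that $|1_A\Sigma1_B|_{4/3}\prec Z(A,B)\prec1$.

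Hence $\operatorname{diag}(G\Sigma G)$ is $\prec\sqrt I$ pointwise. By Eq. (9) and duality, its $L^2$ norm on a cell is $\prec(I\kappa)^{1/4}$. In the norm $\max_A\|1_A\cdot\|_2$, the operator $F$ has size $\prec\delta$, so $U$ is bounded. From this norm to $L^\infty$, $F$ has size $\prec\sqrt I$. Equation (6) now yields

$$\|\varrho\|_\infty\prec g^{-2/9},\qquad\max_A\|1_A\varrho\|_2\prec g^{-3/8}\quad\text{if }\nu=0.\tag{13}$$

The same bounds hold for $\operatorname{diag}\Delta$. Each block of $G(\Sigma+\varrho)$ has $L^4\to L^4$ norm

$$\prec\sqrt\kappa+(g\kappa)^{1/4}\|\varrho\|_\infty\prec g^{-7/72}.\tag{14}$$

Consequently $\|\Delta\|_{1\to4}\le\epsilon I^{1/4}$ and $\|\Delta\|_{4/3\to4}\le\epsilon\sqrt\kappa$. Applying $|G\circ\Delta|_2\le|G|_4|\Delta|_4$ block by block gives $\|G\circ\Delta\|+\|\bar G\circ\Delta\|\le\epsilon$.

*Conditions (R1) and (R2).* By Lemma 1(a) and Eq. (13), $|Q-1|\prec g^{-2/9}$. The new $\sigma$ equals $Q(\theta)^2$, which gives (R1).

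By Eq. (7), $\|TT_y\|_2\le C\delta\sqrt I+C\|P_{t+s}\|_{1\to2}=o(\sqrt I)$. Lemma 1(b) then gives $\|G\|_{1\to4}^4\le(1+o(1))I$. Summing Lemma 1(c) over $CK^4$ neighboring cells gives $\|G\|^2_{4/3\to4}\le(1+o(1))\kappa$. Changing $w$ multiplies both quantities by $e^{-\theta}$, which gives (R2).

*Condition (R3).* For $d_{AB}\le K$ it follows from (R2). Otherwise we apply Eq. (10) to the block $1_AY1_B$, for each position of the atom. We have

$$|1_ATT1_B|_2\le\sum_D\min\big\{\|1_AT1_D\|\,Z(D,B)^2,\ Z(A,D)^2\,\|1_DT1_B\|\big\}.$$

Closeness to $P_{t+s}$ implies $\sum_D\|1_AT1_D\|\le C$, and the cells with $d_{AD}>K/q$ contribute $o(1)$ to this sum. Consider the cells $D$ closer to $A$ than to $B$. They all have $b_{DB}\le2^qb_{AB}$, and those with $d_{AD}\le K/q$ have $b_{DB}\le3b_{AB}$. The other cells are treated symmetrically. Hence $a_1\le Cb_{AB}$, with $C$ independent of $q$.

The same splitting gives

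$$|1_AG\phi G1_B|_4\le C2^qK^4\sqrt\kappa\,b_{AB}\|\phi\|_2,$$

so $\sqrt p\,a_2=o(b_{AB})$.

In $1_A\Delta1_B$, one of the three factors spans a distance at least $d_{AB}/3$. If it is an outer factor, we use (R3) and Eq. (14). If it is $\Sigma$, we use (R3) and the factor $\kappa$ from the two outer resolvents. In both cases the drift is $o(b_{AB})$.

Thus $Z\le[1+C\sqrt\theta+o(1)]b_{AB}<2b_{AB}$ for small $\theta$. Each new cell is covered by $C$ old cells, while distances in cell units shrink by $e^{-\theta/2}$. Taking $e^{q\theta/2}$ large enough gives (R3).

*Condition (R4) and Eq. (12).* Lemma 1(d) gives $X(s)=X(0)+\int_0^se^{-s'}X^2\,ds'+O(\epsilon)$ for $X=T,F$. By Gronwall's inequality, $e^{-s}X(s)=\mathcal R_s(X(0))+O(\epsilon)$. This proves Eq. (12) and $\|F_{\rm new}\|\le(e^{-\theta}+o(1))\delta$.

Finally, for $s\le\theta$ the map $\mathcal R_s$ is 2-Lipschitz on $\|X\|\le2$. So none of the stopping thresholds is reached. ∎

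### C. Conductance

Equation (12) controls (R5) for only $O(\ln g)$ steps. To go further we follow the conductances $\omega_{xy}=\eta_x\eta_yT_{xy}$, from time $t_1=t_0+\theta$ on. There $\nu=0$ and $\eta=\sigma Q$. Define

$$\mathcal E(f)=\tfrac12\iint\omega_{xy}(f_x-f_y)^2=\langle f,\mathcal Lf\rangle,\qquad\mathcal L=\eta Q(1-\mathcal P),\qquad\mathcal P=Q^{-1}T\eta.$$

By Eq. (4), $\mathcal P$ is a reversible Markov operator. The form $\mathcal E$ depends neither on the gauge nor on $w$.

Fix a later step time $t'$, and put $\mu=w_{t'}/w$ and $R=\mu(\mathcal L+\mu)^{-1}$. This symmetric stochastic matrix is also independent of the gauge and of $w$, so it evolves continuously across steps.

Let $A^*$ be the union of a cell $A$ and its eight neighbors. Let $f_A$ be the mean of $f$ on $A$, and $\operatorname{osc}_Af$ its oscillation on $A^*$.

**Lemma 3.** *Before any stop, every real function $f$ satisfies*

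$$\sum_A\int_{A^*}|f-f_A|^2+g\sum_A(\operatorname{osc}_A\mathcal Pf)^2\prec\mathcal E(f).\tag{15}$$

*If $f=R1_S$, where $S$ is a rectangle with sides at most $\ell_{t'}$, then*

$$\sum_A(\operatorname{osc}_Af)^2\prec1,\qquad\max_A(\operatorname{osc}_Af)^2\prec\frac1{\ln(e/\mu)}.\tag{16}$$

*Proof.* Write $P=P_{t+s}$. The rows $\mathcal P_x$ are probability densities with $\|\mathcal P_x\|_2^2\le CI$ and mean jump length $\prec\ell_t$. Also $\|\mathcal P-P\|\le C\delta$. For $n\prec1$, the kernel of $\mathcal P^{2n+2}$ is therefore

$$\langle\mathcal P_x,P^{2n}\mathcal P_y\rangle+O(n\delta I).$$

Evaluate the scalar product in Fourier space, for $x,y\in A^*$. For $|k|\ell_t\le1$, use $\big|\hat{\mathcal P}_x\overline{\hat{\mathcal P}_y}-1\big|\prec|k|\ell_t$. For larger $k$, use Parseval's identity. By Eq. (7), the scalar product is at least

$$\frac1{Cng}-\frac{\Gamma^C}{n^{3/2}g}-Ce^{-n/C}I.$$

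With $n$ a sufficiently large fixed power of $\Gamma$, the kernel is at least $1/(Cng)$ on $A^*\times A^*$. The inequality $1-\mathcal P^{2n+2}\le(2n+2)(1-\mathcal P)$ now bounds the first sum in Eq. (15). The second follows from

$$|\mathcal Pf(x)-f_A|\le\sum_B\|1_B\mathcal P_x\|_2\,\|1_B(f-f_A)\|_2.$$

Now let $f=R1_S$. Then $0\le f\le1$, $\mathcal E(f)\le\mu\|1_S\|_2^2\le Cg$, and

$$f-\mathcal Pf=\mu(1_S-f)/(\eta Q).$$

The set $S$ meets at most $C/\mu$ cells, and $\sum_A\sup_A(\mathcal Pf)^2\prec\|f\|_2^2/g\le C/\mu$. Hence $\sum_A\sup_A|f-\mathcal Pf|^2\prec\mu$. With Eq. (15), this proves the first bound in Eq. (16).

For the second we may assume that $\mu$ is small, and we use a hole-filling argument (cf. Ref. [16]). Measure distances from $A$ in cell units. By the first bound, there is a dyadic $r\in[\mu^{-1/8},\mu^{-1/4}]$ for which the cells meeting the annulus $[r,4r]$ have $\sum(\operatorname{osc}f)^2\prec1/\ln(e/\mu)$.

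Let $f_*$ be the mean of $f$ on this annulus. Let $\chi$ decrease linearly from one at radius $2r$ to zero at radius $3r$, and put $h=\chi(f-f_*)$. Then

$$\mathcal E(h)=\langle\chi h,\mathcal Lf\rangle+\tfrac12\iint\omega_{xy}(\chi_x-\chi_y)^2(f_x-f_*)(f_y-f_*).$$

The first term is $\prec g\mu r^2$. In the second, jumps longer than $r$ contribute $\prec g/r$. The other jumps contribute $\prec r^{-2}\int_{\rm annulus}|f-f_*|^2$, which is $\prec g/\ln(e/\mu)$ by the discrete Poincaré inequality. On $A^*$ we have $|f-f_*-\mathcal Ph|\prec\mu+1/r$. Applying Eq. (15) to $h$ finishes the proof. ∎

**Lemma 4.** *Let $S,S'$ be rectangles as above, and let $\Psi=\mu\langle1_{S'},R1_S\rangle$. Outside probability $2e^{-p}$, for all $t\in[t_1,t']$ before any stop or loss of regularity,*

$$|\Psi(t)-\Psi(t_1)|\prec g\,(e^{t-t'}+g^{-1/8}).\tag{17}$$

*Proof.* With $f=R1_S$ and $f'=R1_{S'}$, Itô's formula reads

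$$d\Psi=-\langle f',d\mathcal L\,f\rangle+\langle d\mathcal L\,f',(\mathcal L+\mu)^{-1}d\mathcal L\,f\rangle.\tag{18}$$

We differentiate $\omega_{xy}=\sigma_x\sigma_yQ_xQ_yT_{xy}$.

*Leading drift.* By Eq. (4), the terms containing $\dot\sigma$ and the Itô term $T\alpha T$ change the form $\mathcal E(f)$ at the rate

$$\int\alpha Q^2\big[-\mathcal P(f^2)+2f\,\mathcal Pf-f^2+\mathcal P(f^2)-(\mathcal Pf)^2\big]=-\int\alpha Q^2(f-\mathcal Pf)^2.$$

After polarization, their contribution to the drift of $\Psi$ is $O(\mu g)$. Over all steps up to $t$ this sums to $O(ge^{t-t'})$.

*Remaining drift.* We test the remaining drift kernel against two functions bounded by one, each supported on a cell. There are five types of terms.

1. *The term $\bar G\circ\Delta$.* On a block, $|G|_2\prec\sqrt g$. By Minkowski's inequality, $|G\Sigma G|_2\prec\|G\|^2_{4/3\to2}\prec\sqrt\kappa$. By Eq. (13), $|G\varrho G|_2\prec g^{-3/8}$. The result is $\prec g^{1/4}$.
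2. *The term $T_{xy}\operatorname{Im}\Delta_{xx}$.* Equation (13) gives $\prec g^{1/8}$.
3. *The remaining Itô term of $T$.* It has norm at most $C\sqrt{I\kappa}$, by the proof of Lemma 1(d). It gives $\prec g^{1/4}$.
4. *The term $T_{xy}\,dQ_x\,dQ_y$.* It is bounded by $CI\,T_{xy}$ and gives $\prec1$.
5. *The term $dQ_x\,dT_{xy}$.* By Cauchy–Schwarz and Eq. (11), it has norm at most $C\sqrt I(I\kappa)^{1/4}$. It gives $\prec g^{1/4}$.

These kernels enter Eq. (18) multiplied by $(f_x-f_y)(f'_x-f'_y)$. On each pair of cells we subtract constants from $f$ and $f'$ and expand the product. By Eq. (16), the total drift is $\prec g^{1/4}$.

*Noise.* The martingale part of $d\omega$ is $\operatorname{Re}\int_z\omega^z(\Xi\,d\beta)_z$, where

$$\omega^z_{xy}=\eta_x\eta_y\big[iT_{xy}(G_{xz}^2/Q_x+G_{yz}^2/Q_y)-2N^z_{xy}\big].$$

By Eq. (11) and (R2), $\int_z\|\omega^z\phi\|_2^2\prec g^{1/4}$ whenever $|\phi|\le1$ is supported on one cell.

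Put $j_z(x)=\int_y\omega^z_{xy}(f_x-f_y)$. For $z\in A$, let $n_z^2=\sum_B(1+d_{AB})^{10}\|1_Bj_z\|_2^2$. Subtracting $f_A$ from $f$ and summing over $A$ gives

$$\int_zn_z^2\prec g^{1/4}\sum_A(\operatorname{osc}_Af)^2\prec g^{1/4}.$$

By symmetry, $j_z$ has integral zero. Equation (15) then gives $|\langle h,j_z\rangle|^2\prec n_z^2\,\mathcal E(h)$ for every $h$. Thus the last term of Eq. (18) has rate $\prec g^{1/4}$.

Similarly, $|\langle f',j_z\rangle|^2\prec g\,n_z^2\max_A(\operatorname{osc}_Af')^2$. By Eq. (16), the martingale part of $\Psi$ has variation rate $\prec g^{5/4}/\ln(e/\mu)$.

There are at most $p$ steps, so the non-leading drifts add up to $\prec g^{3/4}$. The variations form a harmonic series with sum $\prec g^{5/4}$. Outside probability $2e^{-p}$, the martingale is therefore $\prec(pg^{5/4})^{1/2}\prec g^{7/8}$. ∎

*Closing the induction.* Assume regularity at all step times before $t'$. We prove (R5) at $t'$. Let $n=\lceil0.07\ln g\rceil$ and $t=t'-n\theta$, so that

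$$e^{t-t'}\asymp\delta^{14},\qquad\epsilon\le\delta^{14},\qquad2^n\epsilon\le\delta^2.$$

If $t<t_1$, iterating Eq. (12) from $t_0$ already gives (R5). Otherwise, iteration from $t$ gives $T(t')=\mathcal R_{n\theta}(T(t))+O(\delta^2)$.

For $\mu=e^{-s}\le1/2$ and $-2\le X\le1+\mu/4$, direct subtraction gives $\mathcal R_s(X)=\mu(1-X+\mu)^{-1}+O(\mu)$. Since $\mathcal L=1-T+O(g^{-1/5})$ at step times, we obtain

$$\|T(t')-R(t)\|\le C\delta^2.\tag{19}$$

At time $t_1$, the operator $X=\mathcal L-1+P_{t_1}$ has norm $O(\epsilon)$, has negligible distant blocks, and annihilates constants. For $\bar f=\sum_Af_A1_A$ we have

$$1_AX\bar f=\sum_B(f_B-f_A)\,1_AX1_B,\qquad\langle\bar f,X\bar f\rangle=-\tfrac12\sum_{A,B}\langle1_A,X1_B\rangle(f_A-f_B)^2.$$

Splitting $f=\bar f+(f-\bar f)$ and using Eq. (15) gives $|\langle f,Xf\rangle|\prec\epsilon\,\mathcal E(f)$. Therefore

$$\|R(t_1)-P_{t'}\|\prec\delta^{14}.\tag{20}$$

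Partition the torus into boxes with sides $\asymp\delta^2\ell_{t'}$, and let $\Pi$ average over boxes. Each box has $\mu\|1_S\|_2^2\asymp\delta^4g$. By Eqs. (17) and (20), the box-to-box transition probabilities of $R(t)$ and $P_{t'}$ differ by $\prec\delta^{10}$.

There are $O(\delta^{-8})$ boxes within distance $\delta^{-2}\ell_{t'}$ of a given box, and $P_{t'}$ sends mass at most $\delta^2$ farther than that. Both matrices are stochastic, so the Schur test gives $\|\Pi[R(t)-P_{t'}]\Pi\|\prec\delta^2$.

Equation (15) and the discrete Poincaré inequality give $\|(1-\Pi)f\|_2^2\prec\delta^4\mathcal E(f)/\mu$. Since $\mathcal E(R\phi)\le\mu\|\phi\|_2^2$, we get $\|(1-\Pi)R\|\prec\delta^2$ at both times $t$ and $t_1$.

With Eqs. (19) and (20), these bounds yield $\|T(t')-P_{t'}\|\prec\delta^2$. This implies (R5) for small $c$. Hence the state is regular at every step time, outside probability $V^Ce^{-p}$.

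### D. Structure of Hamiltonian eigenstates

At the last step time we have $1\le wV\prec g$. Also $\kappa=g^{-3/4}$, because $L\ge g^5$. It remains to reveal the rest of the potential while retaining some damping.

First add $w\phi$ to $\zeta$, where $\phi=ir(1+\sigma F)\mathbf 1$ and $r>0$ is a small constant. Then $\|\phi\|_\infty\le3r$, and the new resolvent is

$$G'=G+G\phi G+G\phi G'\phi G.$$

It follows that $\|G'\|_{1\to4}^4+\|G'\|_{4/3\to4}^2\le Cg^{-3/4}$. The new value of $\nu$ is

$$\nu'=\phi-\sigma F\phi+O(r^2)=ir[\mathbf 1-(\sigma F)^2\mathbf 1]+O(r^2).$$

Here $\|(\sigma F)^2\mathbf 1\|_\infty\le C\sqrt I\,\delta\sqrt{wV}\prec\delta$. Thus $\operatorname{Im}\nu'\ge r/2$.

Now reveal all the remaining variance by the characteristic flow, at the constant rate $\alpha=\sigma(0)$ for unit time. Along this flow,

$$\zeta_x/w=\nu'_x+\alpha_x(1-s)G'_{xx}-\alpha_x\int_0^sY_{xx}.$$

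So $\eta\ge r/4$ as long as $|Y_{xx}|\le r/8$.

Apply Lemma 1(a)–(c) with $I=Cg^{-3/4}$, $\kappa=g^{-2/3}$, $a=CI^{1/4}$, and $A=B$ the whole torus. We use a bounded number of intervals, each short enough that the row bound at most doubles. Since $p\kappa\to0$, Eq. (8) persists and $Y_{xx}=o(1)$. At the end $G$ contains the complete potential, $|\zeta|\le Cw$, and $\|G_x\|_2\le C$.

The accumulated gauge factor lies in $[\Lambda^{-1},\Lambda]$, where $\Lambda=\exp(Cpg^{-1/5})$. In the original gauge we therefore have

$$G=(H-E-\zeta)^{-1},\qquad|\zeta|\le C\Lambda w,\qquad\sum_y|G_{xy}|^2\le C\Lambda^2/w.$$

Let $\psi$ be any $\ell^2$ unit vector in the spectral subspace $|H-E|\le2/V$. The matrix identity $\psi=G(H-E-\zeta)\psi$ gives

$$|\psi(x)|^2\le C\Lambda^4w\le V^{-1}\exp(g^{1/3}).$$

Maximize over $\psi$, and take a union bound over a $1/V$-net of energies in $J$. The total failure probability is at most $e^{-p/2}$. This proves the theorem. ∎

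For the corollary, apply the theorem to a compact neighborhood of $J$, on the torus centered at $x$. Summing Eq. (2) over energy intervals gives, for all $E\in J$,

$$\operatorname{Im}(H-E-iL^{-1/2})^{-1}_{xx}\le C\exp(\lambda^{-2/3}).$$

The Combes–Thomas bound [17] states that $|(H-E-iy)^{-1}_{xx'}|\le Cy^{-1}e^{-y|x-x'|/C}$ for $0<y\le1$ and any real potential. It transfers the estimate to $\mathbb Z^2$. Taking $E=E_\psi$ gives $|\psi(x)|^2\le CL^{-1/2}\exp(\lambda^{-2/3})\le L^{-1/3}$. A union bound over $x$ completes the proof. ∎

## III. CONCLUSION

For Gaussian disorder and energies in $J$, the eigenstates of the 2D Anderson model stay delocalized up to $\ln L=W^{-1-c}$. Their participation entropy has no transition at any fixed value of $u$, and $e^{a/W}$ cannot be their asymptotic localization length.

The exponent $c$ is small and we have not optimized it. The expected law $\ln\xi\asymp W^{-2}$ remains unproved. We do not treat the box distribution or the band center, for which most of the data in Ref. [4] were obtained, and we make no claim about level statistics. The theorem is thus compatible with those finite-size data, but it rules out the scaling with $u$ as a general weak-disorder law of the model.

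## APPENDIX A: CALCULATION OF THE FREE RESOLVENT

Norms in this appendix use counting measure. The dispersion is $H_0(k)=-2\cos k_1-2\cos k_2$. Its level sets near $J$ are analytic closed convex curves of nonzero curvature. The diagonal free resolvent continues analytically across $J$ with positive imaginary part. The implicit function theorem therefore gives $m$, with $|m|\le C$ and $\operatorname{Im}m\ge1/C$. Put $z=E+\lambda^2m$.

We need three bounds, the first for $1/g\le y\le1$:

$$\big\||H_0-E-iy|^{-1/2}\big\|^2_{2\to4}\le Cy^{-1/4},\qquad\|G^0\|_{1\to4}^4\le(\ln g)^C,\qquad\lambda^2\|G^0\circ G^0\|\le g^{-1/3}.\tag{A1}$$

By analyticity of the symbols, all these kernels decay exponentially on a scale at most $Cg$. It suffices to prove the bounds on $\mathbb Z^2$, and they transfer to tori of side at least $g\Gamma^8$.

*First bound.* By the Stein–Tomas theorem [18], a spectral projection of width $y$ near $J$ has $\ell^2\to\ell^6$ norm $O(y^{1/2})$. Interpolation gives $\ell^2\to\ell^4$ norm $O(y^{3/8})$, and dyadic summation proves the bound. In particular, $\|G^0\|_{4/3\to4}\le Cg^{1/4}$.

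*Second bound.* Stationary phase on the level curves gives $|G^0_{0x}|\le C(1+|x|)^{-1/2}\ln g$. Together with the exponential decay, this proves the bound.

*Third bound.* The symbol of $G^0\circ G^0$ is the average over $k'$ of $[(H_0(k')-z)(H_0(k'+k)-z)]^{-1}$.

For $|k|$ below a small constant, deform $k'$ to $k'-is\nabla H_0(k')$ with a small fixed $s$. Near the Fermi curve both denominators acquire a negative imaginary part of order $s$. Elsewhere their real parts stay away from zero. The symbol is therefore $O(1)$.

For larger $|k|$, the curve and its translate meet either transversally or with opposite normals, in which case their curvatures add. The set where the two denominators are at most $y\le y'$ then has area $O(y\sqrt{y'})$. Dyadic summation bounds the symbol by $C\sqrt g\ln g$.

*The reference kernel.* By the Ward identity, $\varphi(k)=\lambda/(H_0(k)-z)$ has unit $L^2$ norm. Its autocorrelation is $\hat P_0$. Hence

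$$1-|\hat P_0(k)|\ge\tfrac12\big\||\varphi|-|\varphi(\cdot+k)|\big\|_2^2\ge C^{-1}\min(1,g^2k^2).\tag{A2}$$

For the last step, integrate within distance $C/g$ of an arc of the Fermi curve, of fixed length, on which $|H_0(k'+k)-H_0(k')|\ge|k|/C$. Such an arc exists for small $k$ because all normal directions occur. It exists for the other $k$ by compactness, since no nonzero translation preserves the curve.

A complex shift in Plancherel's identity shows that $P_0$ has exponential moments on the scale $g$. The kernel $P_t$ is the law of a sum of symmetric $P_0$-steps, whose number is geometric with mean $e^t$. It therefore has exponential moments on the scale $\ell_t$. This gives the upper bound on $1-|\hat P_t|$ in Eq. (7).

Inserting Eq. (A2) into $\mathcal R_t$ gives the lower bound. It also gives $|\hat P_t|\le C/(1+\ell_t^2k^2)$ for $g|k|\le1$, and $|\hat P_t|\le Ce^{-t}|\hat P_0|$ otherwise. Parseval's identity and Eq. (A1) then yield $\sum_xP_t(0,x)^2\le(\ln g)^C\ell_t^{-2}$, which completes Eq. (7).

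## APPENDIX B: CALCULATION OF THE INITIAL STATE

At $t=0$, Eq. (A1) gives only $\kappa\asymp g^{-1/2}$. Then $p\kappa$ is large, and Lemma 1 does not give the probability we need. We instead prove the estimates with probability $1/2$, and show that they survive every perturbation allowed by Gaussian isoperimetry.

Let $\tau=\lambda^2\Gamma^{-6}$, and let $v'$ have independent Gaussian entries of variance $\lambda^2-\tau$. Our initial state is

$$G'=(H_0+v'-E-\tau m)^{-1}.$$

By the Combes–Thomas bound, $G'$ decays exponentially on the scale $g\Gamma^6$. This gives (R3). It also reduces the other conditions, up to constant factors and negligible errors, to their counterparts on at most $V$ tori of side $\lceil g\Gamma^8\rceil$. We work on one such torus. Its mass is below $g^2$.

*Typical potentials.* Run the characteristic flow from $G^0$ up to time $t_0$, with unrevealed variance $\lambda^2e^{-t}$ and the constant gauge $\operatorname{Im}m$. In each of the $O(\ln g)$ steps, apply Lemma 1 with $p$ replaced by $\Gamma$, and with $I=\Gamma/g$ and $\kappa=Cg^{-1/2}$.

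Since $\Delta=0$, part (a) controls $Q$ and $\eta$. Part (d) keeps $T$ close to $P_t$ and $F$ small, with total error amplification $2^{t_0/\theta}\prec1$. Parts (b) and (c) then propagate Eq. (8), as in the proof of (R2).

With probability at least $1/2$, the revealed potential $v$ therefore admits a self-energy $\zeta$ with $\|\zeta-\tau m\|_\infty\prec g^{-3/2}$ and the following properties. First, $\|T-P_{t_0}\|+\|F\|\prec g^{-1/8}$. Second, in the original gauge and with counting measure,

$$|G_{xx}-m|\prec g^{-1/2},\qquad\|G-G^0\|_{4/3\to4}\prec g^{1/4-1/200},\qquad\tau\|G\|_{1\to4}^4\le C\Gamma/g.\tag{B1}$$

*Rare potentials.* We keep the original gauge and counting measure. A standard Gaussian vector lies within distance $\sqrt{2p}$ of any set of probability $1/2$, except with probability $e^{-p}$ [19]. Outside this event, $v'$ is within $\ell^2$ distance $\lambda\sqrt{2p}$ of a typical $v$. Thus

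$$G'=(1+Gh)^{-1}G,\qquad h=v'-v+\zeta-\tau m,\qquad\|h\|_2\le C\Gamma^{1/2}g^{-1/4}.$$

We first absorb $h$ into the free resolvent. Let $G^h=(H_0+h-z)^{-1}$. Since $|\operatorname{Im}h|\ll1/g$, we have $\|G^h\|\le Cg$.

Take $y=C\Gamma^2/g$ with $C$ large, and set $z_1=E+iy$ and $B=|H_0-z_1|^{-1/2}$. By Eq. (A1), $\|BhB\|\le1/2$. Hence $G^1=(H_0+h-z_1)^{-1}$ has the form $BXB$ with $\|X\|\le2$. The identity

$$G^h=G^1+(z-z_1)(G^1)^2+(z-z_1)^2G^1G^hG^1$$

shows that $G^h=BX'B$ with $\|X'\|\le Cyg$. Therefore

$$\|G^h\|_{4/3\to4}\le C\Gamma^{3/2}g^{1/4},\qquad\|(1+G^0h)^{-1}\|_{4\to4}=\|1-G^hh\|_{4\to4}\le C\Gamma^2.$$

By Eq. (B1), $\|(G-G^0)h\|_{4\to4}\prec g^{-1/200}$. A Neumann series now gives $\|(1+Gh)^{-1}\|_{4\to4}\le C\Gamma^2$. Consequently,

$$\tau\|G'\|_{4/3\to4}^2\le C\Gamma^{-2}g^{-1/2},\qquad\tau\|G'\|_{1\to4}^4\le C\Gamma^9/g.$$

These bounds imply (R2), with room for the constant factors lost in passing to the large torus.

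Finally, $G'-G=-G'hG$. This gives $|G'_{xx}-m|\prec g^{-1/4}$, and hence (R1) after normalization. In the weighted norms of Sec. II, the proof of Eq. (9) gives

$$|G'-G|_4\prec g^{-3/8}\|h/w\|_2\prec g^{-1/8}.$$

Since $|G|_4+|G'|_4\prec1$ on the small torus, $T$ and $F$ change by $\prec g^{-1/8}$ in norm. Thus, outside probability $Ve^{-p}$, the state $G'$ is regular at $t_0$ and has $\|T-P_{t_0}\|\le\epsilon$. ∎
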